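\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\cB}{\check{\mathcal B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bm}{\mathbf{m}}
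\newcommand{\sB}{\mathsf{B}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sing}{Sing}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Loop generators and tame Langlands duality on the projective line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the tamely ramified geometric Langlands equivalence on $\PP^1$ for the category generated by Borel Eisenstein series. The reductive group, the number of marked points and the parabolic level structures are arbitrary. The equivalence respects Frobenius weights and the actions of the affine Hecke categories at the marked points. For general linear groups, it identifies the constructible and the coherent lifts of Drinfeld's loop generators for every star-shaped Dynkin diagram, including those of affine and wild type. We also realize both categories by modules over one algebra that is finite and free over a polynomial ring.
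\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

We construct an equivalence between two categories that contain lifts of Drinfeld's loop generators. The first consists of Eisenstein series on the moduli of parabolic bundles on $\PP^1$. The second consists of coherent sheaves on the moduli of logarithmic connections. The construction works for every reductive group, and it proves the Borel--Eisenstein part of the tamely ramified geometric Langlands conjecture in genus zero.

Let $G$ be a split connected reductive group over a finite field, and let $\check G$ be its dual group over $\kk=\overline{\mathbb Q}_\ell$. Fix a nonempty finite set $S$ of rational points of $\Aff^1\subset\PP^1$ and standard parabolic subgroups $\bP=(P_x)_{x\in S}$. Let $\Bun_\bP$ be the stack of $G$-bundles on $\PP^1$ with a $P_x$-reduction of the fiber at each $x\in S$. Let $\overline{\cA}_\bP$ be the thick subcategory of geometric $\ell$-adic sheaves on $\Bun_\bP$ generated by the Eisenstein series from the Borel subgroup. Let $\cA_\bP$ be its version graded by Frobenius weights. On the dual side, consider the derived stack
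\[
\Loc_\bP=\Big\{(\fp_x,N_x)_{x\in S}\in\prod_{x\in S}T^*(\check G/\check P_x)\ \Big|\ \sum_{x\in S}N_x=0\Big\}\Big/\check G .
\]
It classifies parabolic logarithmic connections on the trivial bundle, the $N_x$ being the residues. A connection is \emph{unipotent} if all the $N_x$ lie in one Borel subalgebra. We write $\Coh(\Loc_\bP)_{\mathrm{unip}}$ for the bounded derived category of coherent sheaves with set-theoretic support on the unipotent connections.

\begin{thm}\label{thm:intro}
For all $G$, $S$ and $\bP$, there are equivalences
\[
\cA_\bP\simeq\Coh^{\Gm}(\Loc_\bP)_{\mathrm{unip}},\qquad
\overline{\cA}_\bP\simeq\Coh(\Loc_\bP)_{\mathrm{unip}},
\]
where $\Gm$ scales the residues. At Iwahori level, they send the basic Eisenstein series to shifted line bundles on the stack of $\check B$-connections.
\end{thm}

Theorem \ref{thm:main} is a more precise form that includes compatibility with Hecke functors and with change of level. We obtain two further results. The category $\cA_\bP$ embeds in the derived category of equivariant modules over an algebra that is finite and free over $\kk[\cg]$ (Corollary \ref{cor:algebra}). For $G=GL_n$, we get an equivalence between Eisenstein sheaves on any weighted projective line and coherent sheaves on an open part of the moduli of modules over the corresponding preprojective algebra (Corollary \ref{cor:quiver}).

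\subsection{Loop generators and Eisenstein series}
Our starting point is \cite{qunell}. There, Qunell extends the multiplication 2-representation of $U_q^+(\mathfrak{sl}_{n+1})$ to an affine one and points to the problem of categorifying loop generators algebraically. His construction uses KLR algebras, and so it depends on the Kac--Moody presentation of the affine algebra. The loop algebra of an infinite-dimensional Kac--Moody algebra has no such presentation.

For star-shaped diagrams there are two geometric substitutes. Kapranov \cite{kap} found the loop generators of $U_q(\hat{\mathfrak{sl}}_2)$ in the Hall algebra of $\PP^1$, where their products are Eisenstein series. Schiffmann \cite{sch} extended this to weighted projective lines; see also \cite{djx}, and \cite{sy} for a KLR-type algebra of $\PP^1$. The other substitute is the K-theoretic Hall algebra of the preprojective algebra \cite{vv}. Shan, Varagnolo and Vasserot \cite{svv} compared the two categorifications for the diagram $A_1$. They observed that their comparison is a mixed form of the Langlands correspondence for $\PP^1$. Each leg added to the diagram is a point of tame ramification, and this leads to Theorem \ref{thm:intro}.

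The unramified geometric Langlands conjecture is now a theorem \cite{glc}, and the tame conjecture is discussed in \cite{bzn,ny}. On $\PP^1$, the case without level structure is due to V.~Lafforgue \cite{laf}. For one and two marked points, the Radon transform reduces the problem to the theorems of Arkhipov--Bezrukavnikov--Ginzburg \cite{abg} and Bezrukavnikov \cite{bez}. Nadler and Yun \cite{ny} treat three points for $SL_2$ and $PGL_2$. Saffat \cite{saf} studies the Hecke module of Eisenstein functions for three points and describes it for $PGL_2$ and $SL_3$. We do not know of an earlier equivalence for a general group and three or more points. In that range, parabolic bundles usually vary in continuous families, and $\Bun_\bP$ has no Bruhat decomposition.

The theorem has three limits. It concerns genus zero. It does not describe cuspidal sheaves or the Eisenstein series built from cuspidal sheaves on larger Levi subgroups. Finally, we match products of loop generators as objects, but we do not prove that the equivalences are monoidal for the Hall products.

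\subsection{Techniques}
We replace $\Loc_\bP$ by its Koszul dual $Z_\bP$, which is a derived fiber product of partial Grothendieck resolutions. Known local equivalences identify the perfect complexes on $Z_\bP$ with the sheaves obtained from the trivial bundle by Hecke modifications at $S$. Testing against these sheaves gives a functor from all sheaves on $\Bun_\bP$ to quasi-coherent complexes on $Z_\bP$. This order of argument, with perfect complexes first and coherent complexes afterwards, comes from \cite{bez}.

Eisenstein series are usually not perfect, so the main problem is to show that the functor loses no information about them. We use two facts. First, every Eisenstein series maps to a perfect object with a cone that is filtered by Eisenstein series. This lifts a property of Lusztig's periodic module \cite{lus}, and it is modeled on the use of wall-crossing functors in \cite{ajs}. Second, Deligne's estimate on weights gives a uniform lower bound for the degrees of morphisms to Eisenstein series. The failure of full faithfulness is therefore bounded below in degree, and the first fact raises any such bound by one.

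To find the image of an Eisenstein series, we show that the direct images of all its line bundle twists along one projection are line bundles. This forces it to be a line bundle on the diagonal of $Z_\bP$. The theory of singular support \cite{ag} then determines the essential image.

\subsection{Organization}
Section \ref{sec:background} fixes notation and states the results that we quote. Section \ref{sec:perfect} treats perfect complexes. Section \ref{sec:eis} proves the two facts about Eisenstein series. We construct the equivalence in Section \ref{sec:equiv}, and we return to loop generators in Section \ref{sec:gln}.

\section{Background}\label{sec:background}

All triangulated categories are $\kk$-linear, idempotent complete, and carry their usual stable enhancements. All functors are derived. Fix $G\supset B\supset T$. Let $U$ be the unipotent radical of $B$, let $W$ be the Weyl group with longest element $w_0$, and let $\widetilde W=X_*(T)\rtimes W$.

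\subsection{Graded sheaves}
We recall how Frobenius weights grade the category of sheaves.

Fix a square root of the Tate twist and put $\langle1\rangle=[1](\frac12)$. For a stack $Y$ of finite type over our finite field, let $D(Y)$ be the category of constructible graded sheaves of Ho and Li \cite{hl}. Mixed complexes define objects of $D(Y)$, compatibly with the six operations. For mixed complexes $M$ and $N$,
\begin{equation}\label{eq:weights}
\Hom(M,N\langle a\rangle[n])=\text{the weight $a$ part of the geometric group }\Ext^{a+n}(M,N).
\end{equation}
If $Y$ is locally of finite type, then $D(Y)$ denotes the union of these categories over the quasi-compact open substacks, under extension by zero.

In any category with a shift $\langle1\rangle$, we put $\RHom^\bullet(M,N)=\bigoplus_a\RHom(M,N\langle a\rangle)$. We write $M\approx N$ if $M\cong N\langle a\rangle$ for some $a$. The subcategory \emph{generated} by a class of objects is the smallest thick subcategory that contains them and is stable under $\langle\pm1\rangle$.

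An additive subcategory $\mathcal T$, closed under summands and $\langle\pm1\rangle$, is \emph{tilting} if $\Hom(M,N[n])=0$ for all $M,N\in\mathcal T$ and $n\neq0$. It then generates a copy of $K^b(\mathcal T)$. Exact functors out of this copy, and natural transformations between them, are determined by their restrictions to $\mathcal T$.

We also use the \emph{contraction lemma} \cite{bra}. Suppose that $\Gm$ contracts an affine scheme to a point. Then the cohomology of an equivariant complex is its stalk at that point, and its compactly supported cohomology is its costalk there.

\subsection{Coherent sheaves}\label{subsec:coh}
We introduce the Koszul dual of $\Loc_\bP$ and two tools for recognizing sheaves on it.

Identify $\cg$ with its dual by an invariant form. Put $R=\kk[\cg]$, graded with linear functions in degree $2$, and put $\GG=\check G\times\Gm$. The shift $\langle1\rangle$ is the twist by the basic character of $\Gm$. For a standard parabolic $P$, let
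\[
X_P=\{(\epsilon,\fp)\in\cg\times\check G/\check P\mid\epsilon\in\fp\}.
\]
Thus $X_G=\cg$. All the $X_P$ are smooth of the same dimension, and their canonical bundles are trivial up to a grading shift. We write $\cB=\check G/\check B$.

\begin{defn}
Let $Z_\bP$ be the derived fiber product over $\cg$ of the varieties $X_{P_x}$ for $x\in S$. Let $\bB$ be the level with $P_x=B$ for all $x$, and let $d\colon X_B\to Z_\bB$ be the diagonal.
\end{defn}

If $P_x\subset P'_x$ for all $x$, we denote the projection $Z_\bP\to Z_{\bP'}$ by $\check\pi$. It is proper and quasi-smooth, and $\check\pi^!\approx\check\pi^*$.

The derived scheme $Z_\bP$ is quasi-smooth. The differential of $X_P\to\cg$ at $(\epsilon,\fp)$ has image $\fp+[\cg,\epsilon]$. Hence the scheme of singularities in the sense of \cite{ag} is
\[
\Sing Z_\bP=\Big\{(\epsilon,(\fp_x),(N_x))\ \Big|\ \epsilon\in\fp_x,\ N_x\in\fp_x^\perp,\ [\epsilon,N_x]=0,\ \sum_xN_x=0\Big\}.
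\]
Here $\fp^\perp$ is the nilradical of $\fp$. The singular codifferential of $\check\pi$ does not change $(N_x)$. Let $\Lambda\subset\Sing Z_\bP$ be the closed subset where all the $N_x$ lie in one Borel subalgebra.

For a closed conical subset $C\subset\Sing Z$, let $\Coh_C(Z)$ be the category of coherent complexes with singular support in $C$. We quote the following from \cite[\S\S3.3, 7.6, 7.8, 8.4, 9.2]{ag}. It applies to the stacks $Z_\bP/\GG$, which are global complete intersections.

\begin{prop}[\cite{ag}]\label{prop:ag}
Let $f\colon Z\to Z'$ be a schematic morphism of global complete intersection stacks.
\begin{enumerate}
\item The categories $\Coh_C(Z)$ and $\Coh_{C'}(Z)$ generate $\Coh_{C\cup C'}(Z)$.
\item If $f$ is proper, then $f_*\Coh_C(Z)$ generates $\Coh_{f_*C}(Z')$, where $f_*C=\{(f(z),\xi)\mid(z,f^*\xi)\in C\}$.
\item If $f$ is quasi-smooth, then $\Perf(Z)\otimes f^*\Coh_{C'}(Z')$ generates $\Coh_{f^*C'}(Z)$, where $f^*C'=\{(z,f^*\xi)\mid(f(z),\xi)\in C'\}$.
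\end{enumerate}
\end{prop}

Let $\Loc_{\check B}$ be the smooth stack $\{(N_x)\in(\check\fb^\perp)^S\mid\sum N_x=0\}/\check B$. It maps to $\Loc_\bB$ by taking all the flags equal to $\check\fb$.

\begin{prop}[Linear Koszul duality \cite{mir1,mir2}]\label{prop:koszul}
There is an equivalence $\Coh^\GG_\Lambda(Z_\bP)\simeq\Coh^{\Gm}(\Loc_\bP)_{\mathrm{unip}}$ that turns $\langle1\rangle[-1]$ into the grading shift. For $\bP=\bB$, it sends line bundles on the diagonal to shifted line bundles on $\Loc_{\check B}$.
\end{prop}

\begin{proof}
Over $\prod_x\check G/\check P_x$, the derived scheme $Z_\bP$ is the intersection of two subbundles of the trivial bundle $\cg^S$, namely $\bigoplus_x\fp_x$ and the diagonal. The derived intersection of their orthogonals, modulo $\check G$, is $\Loc_\bP$. Linear Koszul duality followed by Grothendieck duality identifies the two graded coherent categories, with the stated effect on shifts.

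The cohomological operators that define singular support on $Z_\bP$ become the linear functions of the $N_x$; see \cite[Appendix H]{ag}. This matches the two support conditions. Over the diagonal of $\cB^S$, both pairs of subbundles intersect in constant rank. Koszul duality exchanges line bundles on these classical intersections, up to shift, and this gives the last claim.
\end{proof}

\begin{lem}\label{lem:graph}
Fix $x\in S$, and let $p\colon Z_\bB\to X_B$ be the projection to the factor at $x$. Let $\cG\in\QCoh^\GG(Z_\bB)$. Suppose that $p_*(\cG\otimes\cL)$ is a line bundle in degree zero for every $\check G$-equivariant line bundle $\cL$ on $\cB^{S\setminus x}$. Then $\cG\cong d_*p_*\cG$.
\end{lem}

\begin{proof}
Direct image along the closed embedding $Z_\bB\to X_B\times\cB^{S\setminus x}$ is t-exact and conservative, so we first view $\cG$ on this product. Choose a very ample equivariant line bundle $\cO(1)$ on $\cB^{S\setminus x}$. The structure sheaf of the diagonal of $\cB^{S\setminus x}$ lies in the thick subcategory generated by the $\cO(a)\boxtimes\cO(b)$. Hence $\cG$ lies in the one generated by the $p_*(\cG(a))\boxtimes\cO(b)$, and so it is bounded and coherent.

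Now take $a\gg0$. By Serre vanishing, the hypothesis implies that $\cG$ is a sheaf, that it is flat over $X_B$, and that its fibers have Hilbert polynomial $1$. It is therefore a line bundle on the graph of a $\GG$-equivariant morphism $f\colon X_B\to\cB^{S\setminus x}$. The group $\Gm$ contracts $X_B$ to $\cB$ and acts trivially on the target, so $f$ factors through $\cB$. The only $\check G$-equivariant endomorphism of $\cB$ is the identity. Thus the graph is the diagonal. Since $\cG$ is a sheaf, this identifies it on $Z_\bB$ as well.
\end{proof}

\subsection{Hecke categories}\label{subsec:hecke}
We state the local equivalences that we use, and we express the Hecke action by kernels.

Let $K_P\subset G[[t]]$ be the preimage of $P$, and write $K=K_G$ and $I=K_B$. Let $\cM_P$ be the additive category of graded sheaves on $K\backslash G((t))/K_P$ formed by sums of shifts $\langle a\rangle$ of the weight zero intersection complexes of Schubert varieties. Define $\cH$ on $I\backslash G((t))/I$ in the same way. These categories are tilting by pointwise purity, and convolution preserves them by the decomposition theorem. The category $\cM_G$ has unit $\mathbf1$ and acts on $\cM_P$ from the left. The category $\cH$ acts on $\cM_B$ from the right. Every map that forgets part of a level structure is denoted by $\pi$. These maps are smooth and proper.

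For $w\in\widetilde W$, let $\Delta_w\in K^b(\cH)$ be the extension by zero of the constant sheaf on $IwI$. It is invertible. For a simple affine reflection $s$, let $\sB_s\in\cH$ be the constant sheaf on $\overline{IsI}$. It is self-dual for convolution up to a shift $\langle a\rangle$. The objects $\sB_s$, together with the $\Delta_\omega$ for $\omega$ of length zero, generate $K^b(\cH)$ under convolution. The \emph{Wakimoto sheaves} $J_\lambda$, for $\lambda\in X_*(T)$, are determined by $J_\lambda*J_\mu\cong J_{\lambda+\mu}$ and by $J_\lambda=\Delta_{t^\lambda}$ for dominant $\lambda$. This is the usual convention after inversion on $G((t))$.

\begin{thm}[\cite{abg,bf,dodd,mr}]\label{thm:local}
For each $P$, there is a generating tilting subcategory $\cV_P\subset\Coh^\GG(X_P)$ and a graded equivalence $\cM_P\simeq\cV_P$, written $m\mapsto\cE_m$, with the following properties.
\begin{enumerate}
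\item The category $\cV_G$ consists of the sheaves $V\otimes\cO_{\cg}$ for $V\in\operatorname{Rep}\GG$. The equivalence for $G$ is monoidal, and it takes the commutativity constraint of fusion to the flip.
\item The equivalences are $\cM_G$-linear. They identify $\pi^*$ and $\pi_*$ with $\check\pi^*$ and $\check\pi_*$ as $\cM_G$-linear functors.
\item The induced equivalence $K^b(\cM_B)\simeq\Coh^\GG(X_B)$ sends $\pi^*\mathbf1*J_\lambda$ to a line bundle $\cL_\lambda$. Up to grading shift, the $\cL_\lambda$ are the pullbacks of all the $\check G$-equivariant line bundles on $\cB$.
\end{enumerate}
\end{thm}

In (1), the flip carries the usual sign on objects with odd stalks. Every indecomposable object has a shift with even stalks, and even and odd objects have no morphisms between them. We may therefore compute with even objects and ignore the sign.

We explain how this form of the theorem follows from the references. The isogeny $G\to G_{\mathrm{ad}}\times G_{\mathrm{ab}}$ reduces it to the groups considered there, since it only selects connected components on one side and central characters on the other. The case $P=G$ is \cite{bf}. The case $P=B$ is \cite{dodd,mr}, which refine \cite{abg}. It includes (3) and an identification of $-*\sB_s$ with $\check\pi_s^*\check\pi_{s*}$ for $s\in W$, where $\check\pi_s$ is the projection for the minimal parabolic. In both cases, the proof compares equivariant cohomology with restriction to the Kostant slice. These two functors are fully faithful and have the same image in graded modules over $\kk[\check{\mathfrak t}]^{W_P}$ with an action of the regular centralizer. Both turn the action of $\cM_G$ into tensor product over $\kk[\check{\mathfrak t}]^W$. This gives linearity, and hence (2) for $B\subset G$.

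For general $P$, let $\cV_P$ consist of the summands of objects of $\check\pi_*\cV_B$. The functor $\check\pi^*\check\pi_*$ is a summand of a product of functors $\check\pi_s^*\check\pi_{s*}$, as a kernel. For $P=G$ this follows from the decomposition theorem and the cases already known. For other $P$, apply this statement to the Levi subgroup and change base. It follows by adjunction that $\cV_P$ is tilting, and it generates because the identity is a summand of $\check\pi_*\check\pi^*$. Finally, equivariant cohomology and Kostant restriction turn direct and inverse images into restriction and extension of scalars along $\kk[\check{\mathfrak t}]^{W_P}\subset\kk[\check{\mathfrak t}]$. By adjunction, they are fully faithful on $\cM_P$ and $\cV_P$, and their images agree. This gives (2).

For $m\in\cM_P$, let $m^\vee$ be the convolution dual, so that $-*m^\vee$ is right adjoint to $-*m$. The object $m'*m^\vee$ lies in $\cM_G$ and represents $F\mapsto\Hom(F*m,m')$. Therefore
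\begin{equation}\label{eq:inner}
\cE_{m'*m^\vee}\cong\RHom_{X_P}(\cE_m,\cE_{m'}).
\end{equation}
Here and below, a subscript naming a space means that we do not take $\GG$-invariants. In particular, the right side is a free $R$-module of finite rank, placed in degree zero.

\begin{defn}\label{defn:A}
Choose $m_P\in\cM_P$ such that $\cE_{m_P}$ generates the nonequivariant category $\Perf(X_P)$. This is possible because finitely many equivariant line bundles generate it. Put
\[
A_P=\End_{X_P}(\cE_{m_P}),\qquad A_\bP=\bigotimes_{x\in S}A_{P_x},
\]
where the tensor product is over $R$.
\end{defn}

The algebra $A_B$ is a form of the noncommutative Grothendieck resolution of \cite{bm}. Since each $A_P$ is free over $R$, the tensor product is also the derived one. The K\"unneth formula then identifies $\QCoh^\GG(Z_\bP)$ with the derived category of $\GG$-equivariant right $A_\bP$-modules.

For $h\in\cH$, the functor $-*h$ is $\cM_G$-linear. It is thus given by an equivariant $A_B$-bimodule on which the two actions of $R$ agree. Equivalently, it has a kernel $\cK_h$ on $X_B\times_{\cg}X_B$. The assignment $h\mapsto\cK_h$ is monoidal and extends to $K^b(\cH)$. We write $-*_x\cK_h$ for the action of this kernel on the factor of $Z_\bB$ at $x$. It preserves coherent complexes, because for $h\in\cH$ the bimodule is finitely generated and projective on each side.

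By Theorem \ref{thm:local}(3), the kernel of $J_\lambda$ sends $\cL_\mu$ to $\cL_{\mu+\lambda}$ for every $\mu$. Lemma \ref{lem:graph} for two points gives
\begin{equation}\label{eq:wak}
\cK_{J_\lambda}\cong d_*\cL_\lambda .
\end{equation}

\section{Perfect complexes}\label{sec:perfect}

We write $-*_x-$ for Hecke modification at the point $x$.

\subsection{Bundles without level structure}
We describe the Hecke translates of the trivial bundle. Part (1) of the next lemma is due to Lafforgue \cite{laf}.

Let $\OO\in D(\Bun_G)$ be the extension by zero of the constant sheaf on the open substack $\mathrm{pt}/G$ of trivial bundles.

\begin{lem}\label{lem:unram}
\leavevmode
\begin{enumerate}
\item For $F\in\cM_G$, the map $\RHom(\mathbf1,F)\to\RHom(\OO,\OO*_0F)$ is an isomorphism.
\item The action of $\prod_{x\in S}\cM_G$ on $D(\Bun_G)$ by Hecke functors at the points of $S$ is isomorphic to the action at $0$ through the convolution functor $\prod_{x\in S}\cM_G\to\cM_G$. Here convolution is made monoidal by the commutativity constraint.
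\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\OO*_0F=u_!F$, where $u\colon G\backslash\mathrm{Gr}\to\Bun_G$ glues a point of the affine Grassmannian to the trivial bundle. The preimage of the trivial bundles is the open $G[t^{-1}]$-orbit of the base point. The map in question is obtained by taking $G$-equivariant cohomology of the map from the costalk of $F$ at the base point to the compactly supported cohomology of $F$ on this orbit. Loop rotation contracts the orbit to the base point, so the contraction lemma applies.

(2) Use the coordinate $t-y$ at a variable point $y\in\Aff^1$. The objects $M*_yF$ are the fibers of a sheaf $\mathsf H(M,F)$ on $\Bun_G\times\Aff^1$. We claim that it is pulled back from $\Bun_G$. Pullback is fully faithful, so this can be checked geometrically. Likewise, equivariance for the translation group $\mathbb G_a$ of $\PP^1$ is a property that passes to cones and summands. The Harder--Narasimhan strata of $\Bun_G$ are stable under $\mathbb G_a$, and they are classifying stacks of connected groups. Every constructible complex is built from constant sheaves on the strata, so it is $\mathbb G_a$-equivariant. Equivariance of $M$ shows that $\mathsf H(M,F)$ is the pullback of $M*_0F$ along an action map. Equivariance of $M*_0F$ then proves the claim.

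By iteration, applying $F_1,\dots,F_r$ at independent variable points gives a sheaf on $\Bun_G\times\Aff^r$ that is pulled back from $\Bun_G$. Its fibers are canonically identified, naturally in all arguments, and morphisms between such sheaves are constant along $\Aff^r$. The isomorphism that exchanges two Hecke functors at distinct points extends across the diagonal. There it is the commutativity constraint, by the definition of fusion. So the identification of the fiber at $(x)_{x\in S}$ with the fiber at $(0,\dots,0)$ is monoidal.
\end{proof}

\subsection{Adding level structure}
We now embed the perfect complexes on $Z_\bP$ in the category of sheaves on $\Bun_\bP$.

For $\bm=(m_x)\in\prod_x\cM_{P_x}$, let $\OO(\bm)\in D(\Bun_\bP)$ be obtained from $\OO$ by applying $-*_xm_x$ for all $x$. Let $\cE(\bm)$ be the tensor product on $Z_\bP$ of the pullbacks of the $\cE_{m_x}$.

\begin{prop}\label{prop:iota}
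There are fully faithful exact functors
\[
\iota\colon\Perf^\GG(Z_\bP)\to D(\Bun_\bP),\qquad\cE(\bm)\mapsto\OO(\bm).
\]
They commute with $\langle1\rangle$ and intertwine $\check\pi^*,\check\pi_*$ with $\pi^*,\pi_*$. For $\bP=\bB$ and $h\in K^b(\cH)$, they intertwine $-*_x\cK_h$ with $-*_xh$.
\end{prop}

\begin{proof}
Put $F_x=m'_x*m_x^\vee$, and let $F$ be the convolution of the $F_x$. Adjunction, Lemma \ref{lem:unram} and \eqref{eq:inner} give
\begin{align*}
\RHom(\OO(\bm),\OO(\bm'))&\cong\RHom(\OO,\OO*_0F)\cong\RHom(\mathbf1,F)\\
&\cong\Big(\bigotimes_{x\in S}\RHom_{X_{P_x}}(\cE_{m_x},\cE_{m'_x})\Big)^\GG\cong\RHom(\cE(\bm),\cE(\bm')).
\end{align*}
The tensor product is over $R$, and the last step is the K\"unneth formula. Each factor is a free module in degree zero, so the whole complex is in degree zero.

On the left, composition is computed from the maps $(m''_x*m_x'^\vee)*(m'_x*m_x^\vee)\to m''_x*m_x^\vee$ and from the exchange of Hecke functors at distinct points. Under \eqref{eq:inner}, these maps are composition on $X_{P_x}$. By Lemma \ref{lem:unram}(2) and Theorem \ref{thm:local}(1), the exchange is the flip of tensor factors. So our isomorphisms respect composition, and they give an equivalence between the two tilting subcategories formed by summands of sums of these objects.

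The $\cE(\bm)$ generate $\Perf^\GG(Z_\bP)$, so the equivalence extends to $\iota$. The computation is natural with respect to $\cM_G$-linear functors applied to any one of the $m_x$. This gives the compatibilities on the tilting subcategories, for $\pi^*$, for $\pi_*$ and for $h\in\cH$. They extend to bounded complexes.
\end{proof}

We call an object of $D(\Bun_\bP)$ \emph{perfect} if it lies in the image of $\iota$.

\section{Eisenstein series}\label{sec:eis}

\subsection{The periodic module}
We define the Eisenstein series at Iwahori level and compute the Hecke action on them.

The double cosets $T[[t]]U((t))\backslash G((t))/I$ are indexed by $\widetilde W$. For $w\in\widetilde W$ and a simple affine reflection $s$, write $w\prec ws$ if $w$ conjugates the affine root subgroup of $s$ into $U((t))$. We call such a step an \emph{ascent}. Exactly one of $w\prec ws$ and $ws\prec w$ holds, and the relation is invariant under left multiplication by translations. If $w\in W$, or if $w=t^\lambda$ with $\lambda$ dominant, then $IwI\subset U((t))wI$. So every step along a reduced expression of such a $w$ is an ascent.

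\begin{defn}
For $\bw=(w_x)\in\widetilde W^S$, let $Y_\bw$ be the stack of the following data: a point of $\Bun_\bB$, a $T$-bundle of degree zero on $\PP^1$, and a $B$-reduction over $\PP^1\setminus S$ whose induced $T$-bundle is identified with the given one. We require the relative position at each $x\in S$ to be $w_x$. The \emph{Eisenstein series} $E_\bw\in D(\Bun_\bB)$ is the direct image with compact support of the constant sheaf on $Y_\bw$.
\end{defn}

Write $w_x=t^{\lambda_x}v_x$ with $v_x\in W$. The $B$-reduction extends uniquely over $S$. Hence $Y_\bw$ is the stack of $B$-bundles of a fixed degree, determined by $\lambda=\sum_x\lambda_x$, together with a flag in relative position $v_x$ at each $x$. It is smooth and of finite type. If all $v_x=1$, we write $E_\lambda$ for $E_\bw$ and call it \emph{basic}. Since $H^1(\PP^1,\cO)=0$, the stack of $B$-bundles of degree zero is $\mathrm{pt}/B$.

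\begin{defn}
Let $\cA_\bP\subset D(\Bun_\bP)$ be generated by the $\pi_*E_\bw$. Let $\overline{\cA}_\bP$ be the thick subcategory of geometric sheaves generated by the same objects. Let $\cF\subset\cA_\bB$ be the smallest class that contains all $E_\bw\langle a\rangle$ and is closed under extensions.
\end{defn}

The class $\cF$ is not closed under the cohomological shift $[1]$. In the next lemma, $\bw s$ and $\bw\omega$ are obtained by multiplying the entry at $x$ on the right.

\begin{lem}\label{lem:periodic}
\leavevmode
\begin{enumerate}
\item Suppose that $w_x\prec w_xs$. Then $E_\bw*_x\Delta_s\cong E_{\bw s}$ and $E_{\bw s}*_x\sB_s\approx E_\bw*_x\sB_s$. There is also a distinguished triangle
\[
E_{\bw s}\to E_\bw*_x\sB_s\to E_\bw\to.
\]
\item If $\omega$ has length zero, then $E_\bw*_x\Delta_\omega\cong E_{\bw\omega}$.
\item We have $E_\mu*_xJ_\lambda\cong E_{\mu+\lambda}$. Every $E_\bw$ is obtained from a basic Eisenstein series by applying $\Delta_{v_x}$ at each $x$, with $v_x\in W$.
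\item The functors $-*_x\sB_s$ and $-*_x\Delta_\omega$ preserve $\cF$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi_s$ be the $\PP^1$-bundle that replaces $I$ at $x$ by the minimal parahoric subgroup for $s$. Then $-*_x\sB_s=\pi_s^*\pi_{s*}$. Consider the fiber of $\pi_s$ through a point of $Y_\bw$ or $Y_{\bw s}$. One point of this fiber has position $w_x$, and the complementary affine line has position $w_xs$. So the $\PP^1$-bundle over $Y_\bw$ obtained by base change of $\pi_s$ has $Y_\bw$ as a closed section and $Y_{\bw s}$ as the open complement. Base change gives the first isomorphism and the triangle. The map $Y_{\bw s}\to Y_\bw$ is an affine line bundle that commutes with $\pi_s$, which gives the second isomorphism. This proves (1).

Part (2) holds because $\omega$ normalizes $I$. Part (3) follows from (1) and (2) along reduced expressions of dominant translations and of elements of $W$. Part (4) follows from (1) and (2).
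\end{proof}

Thus $\cA_\bB$ is generated by $E_0$ under the Hecke actions. The categories $\cA_\bP$ are stable under $\pi_*$ by definition. They are stable under $\pi^*$ because $\pi^*\pi_*$ is a Hecke functor at Iwahori level, and every object is a summand of its image under $\pi_*\pi^*$.

Let $\bB_x$ be the level that equals $B$ at $x$ and $G$ at the other points. Then $Z_{\bB_x}=X_B$.

\begin{lem}\label{lem:onepoint}
On $\Bun_{\bB_x}$, we have $\pi_*E_\lambda\cong\iota(\cL_\lambda)$.
\end{lem}

\begin{proof}
The stack $\mathrm{pt}/B$ is the open substack of $\Bun_{\bB_x}$ on which the bundle is trivial. So $\pi_*E_0=\pi^*\OO=\iota(\cO)$. Now apply $-*_xJ_\lambda$, and use Lemma \ref{lem:periodic}(3) and Theorem \ref{thm:local}(3).
\end{proof}

\subsection{Mapping to perfect objects}
We show that each Eisenstein series is the first step in a filtration of a perfect object.

\begin{prop}\label{prop:embed}
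For every $\bw$, there is a distinguished triangle $E_\bw\to Q\to N\to$ in which $Q$ is perfect and $N\in\cF$.
\end{prop}

\begin{proof}
Suppose first that $w_x=t^{\mu_x}w_0$ for all $x$, and put $\mu=\sum_x\mu_x$. Let $Q=\pi^*\pi_*E_\mu$, where $\pi$ forgets all the flags. It is perfect by Lemma \ref{lem:onepoint} and Proposition \ref{prop:iota}. It is the direct image of the constant sheaf on the stack of $B$-bundles of the given degree with arbitrary flags at $S$. Stratify this stack by the relative positions of the flags. The open stratum is $Y_\bw$, and the other strata are of the form $Y_{\bw'}$. This gives the triangle.

Next, suppose that we have a triangle for $\bw$ and that $w_x\prec w_xs$. Consider the composite
\[
E_{\bw s}\to E_\bw*_x\sB_s\to Q*_x\sB_s.
\]
The target is perfect by Proposition \ref{prop:iota}. The cone is an extension of $N*_x\sB_s$ by $E_\bw$, so it lies in $\cF$ by Lemma \ref{lem:periodic}. Hence the claim holds for $\bw s$. In the same way, it passes from $\bw$ to $\bw\omega$.

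It remains to reach an arbitrary element $t^\lambda v$ from some $t^\mu w_0$ by ascents and by elements of length zero. Let $2\rho$ be the sum of the positive coroots. The element $t^{2\rho}$ is maximal in $Wt^{2\rho}$, so it has a reduced expression that begins with one for $w_0$. The rest of this expression is a chain of ascents from $t^{\lambda-2\rho}w_0$ to $t^\lambda$. A reduced expression for $v$ continues the chain to $t^\lambda v$.
\end{proof}

\subsection{Controlling weights}
We bound the degrees of morphisms to $\cF$. It is essential that the bound does not depend on the target.

\begin{prop}\label{prop:bound}
For every $M\in\cA_\bB$, there is an integer $c$ such that $\RHom^\bullet(M,N)$ has cohomology in degrees $\geq c$ for all $N\in\cF$.
\end{prop}

\begin{proof}
The objects $M$ with this property form a thick subcategory. It is stable under $\sB_s$ and $\Delta_\omega$, since the right adjoints of these functors preserve $\cF$ by Lemma \ref{lem:periodic}(4). It is therefore stable under all Hecke functors at $S$. Any two Eisenstein series differ by an invertible Hecke functor. So it is enough to treat $M=E_\bw$ with $w_x=w_0$ for all $x$. We may also assume that $N$ is an Eisenstein series, since a bound $c$ is preserved by extensions and by $\langle\pm1\rangle$.

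For this $\bw$, we have
\[
Y_\bw=B\backslash(Bw_0B/B)^S\cong U^{|S|-1}/T.
\]
The map $p\colon Y_\bw\to\Bun_\bB$ is smooth. Indeed, $Y_\bw$ is open in $G\backslash\big(G/B\times(G/B)^S\big)$, and $G\backslash(G/B)^S$ is open in $\Bun_\bB$. Hence $p^!\approx p^*$. Up to a shift $\langle a\rangle$, the geometric complex of morphisms from $M$ to $N$ is therefore $R\Gamma(U^{|S|-1}/T,p^*N)$. The cocharacter $2\rho$ contracts $U^{|S|-1}$ to the identity. By the contraction lemma, this complex is the $T$-equivariant cohomology of a single stalk of $N$.

The sheaf $N$ is a direct image with compact support of a constant sheaf, so it has weights $\leq0$ \cite{del}. The cohomology of $\mathrm{pt}/T$ is pure. Thus the $r$th geometric $\Ext$ group from $M$ to $N$ has weights $\leq r$. By \eqref{eq:weights}, $\Hom(M,N\langle a\rangle[n])=0$ whenever $n<0$.
\end{proof}

\section{The equivalence}\label{sec:equiv}

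\subsection{Defining the functor}
We define a contravariant functor by testing against perfect objects, and we compute it on Eisenstein series.

The category $\QCoh^\GG(Z_\bP)$ is the ind-completion of $\Perf^\GG(Z_\bP)$. So for each $M\in D(\Bun_\bP)$, there is a unique $\Psi(M)\in\QCoh^\GG(Z_\bP)$ with a natural isomorphism
\begin{equation}\label{eq:psi}
\RHom(\cP^\vee,\Psi(M))\cong\RHom(M,\iota\cP)\qquad\text{for }\cP\in\Perf^\GG(Z_\bP).
\end{equation}
The functor $\Psi$ is exact and contravariant. Since $\iota$ is fully faithful, $\Psi(\iota\cP)\cong\cP^\vee$. Proposition \ref{prop:iota}, adjunction and \eqref{eq:wak} give
\begin{equation}\label{eq:psihecke}
\Psi\pi^*\cong\check\pi^*\Psi,\qquad\Psi\pi_*\approx\check\pi_*\Psi,\qquad\Psi(M*_xJ_\lambda)\cong\Psi(M)\otimes\cL_{x,\lambda}^{-1},
\end{equation}
where $\cL_{x,\lambda}$ is the pullback of $\cL_\lambda$ from the factor at $x$. For example, up to grading shift we have
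\[
\RHom(\pi_*M,\iota\cP)\cong\RHom(M,\iota\check\pi^*\cP)\cong\RHom(\check\pi^*\cP^\vee,\Psi M)\cong\RHom(\cP^\vee,\check\pi_*\Psi M).
\]

\begin{prop}\label{prop:image}
We have $\Psi(E_\lambda)\approx d_*\cL_\lambda^{-1}$. The complexes $\Psi(N)$ for $N\in\cF$ are coherent, and their cohomology lies in a bounded range of degrees that does not depend on $N$.
\end{prop}

\begin{proof}
Fix $x\in S$ and coweights $\mu_y$ for $y\neq x$, with sum $\mu$. Let $p\colon Z_\bB\to X_B$ be the projection at $x$, and let $\pi$ be the map to $\Bun_{\bB_x}$. By \eqref{eq:psihecke}, Lemma \ref{lem:periodic}(3) and Lemma \ref{lem:onepoint},
\[
p_*\Big(\Psi(E_\lambda)\otimes\bigotimes_{y\neq x}\cL_{y,\mu_y}^{-1}\Big)\approx\Psi(\pi_*E_{\lambda+\mu})\cong\cL_{\lambda+\mu}^{-1}.
\]
So Lemma \ref{lem:graph} applies, and it gives the first claim.

For $s\in W$, the complex $\Psi(M*_x\Delta_s)$ is the cone of a morphism from $\Psi(M)$ to a grading shift of $\check\pi_s^*\check\pi_{s*}\Psi(M)$. The functor $\check\pi_s^*\check\pi_{s*}$ preserves coherence and has finite cohomological amplitude. By Lemma \ref{lem:periodic}(3), each $E_\bw$ is obtained from a basic Eisenstein series by at most $|S|\,l(w_0)$ such steps. This proves the second claim for Eisenstein series, and hence for their extensions.
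\end{proof}

The derived scheme $Z_\bP$ is quasi-smooth, so $\mathbb D=R\mathcal Hom(-,\cO)$ is an anti-autoequivalence of $\Coh^\GG(Z_\bP)$.

\begin{defn}
We set $\LL=\mathbb D\circ\Psi\colon\cA_\bP\to\Coh^\GG(Z_\bP)$.
\end{defn}

Here is the precise form of our main result.

\begin{thm}\label{thm:main}
The functor $\LL$ is an equivalence
\[
\cA_\bP\xrightarrow{\ \sim\ }\Coh^\GG_\Lambda(Z_\bP).
\]
It commutes with $\langle1\rangle$. It intertwines $\pi^*,\pi_*$ with $\check\pi^*,\check\pi_*$, up to grading shift. At Iwahori level, we have $\LL(E_\lambda)\approx d_*\cL_\lambda$, and there are natural isomorphisms $\LL(M*_xh)\cong\LL(M)*_x\cK_h$ for all $x\in S$ and $h\in K^b(\cH)$.
\end{thm}

\subsection{Verifying full faithfulness}
We combine the results of Section \ref{sec:eis} to prove everything in Theorem \ref{thm:main} except the description of the image.

\begin{prop}\label{prop:ff}
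The functor $\Psi$ is fully faithful on $\cA_\bP$.
\end{prop}

\begin{proof}
Let $\pi\colon\Bun_\bB\to\Bun_\bP$ be the projection, and fix $M\in\cA_\bP$. For $N\in D(\Bun_\bB)$, let $C(N)$ be the cone of
\[
\RHom^\bullet(M,\pi_*N)\to\RHom^\bullet(\Psi\pi_*N,\Psi M).
\]
Then $C$ is an exact functor. If $N$ is perfect, then so is $\pi_*N$, and $C(N)=0$ by \eqref{eq:psi}.

There is an integer $c$ such that $C(N)$ has cohomology in degrees $\geq c$ for all $N\in\cF$. For the first term of the cone, this is Proposition \ref{prop:bound} applied to $\pi^*M$. For the second, note that $\Psi M$ is bounded below. By Proposition \ref{prop:image}, the complexes $\Psi\pi_*N\approx\check\pi_*\Psi N$ are bounded above uniformly in $N$.

Now take a triangle $E_\bw\to Q\to N\to$ from Proposition \ref{prop:embed}. Since $C(Q)=0$, we have $C(E_\bw)\cong C(N)[-1]$. So $C(E_\bw)$ has cohomology in degrees $\geq c+1$ for every $\bw$. The same then holds for every object of $\cF$, and we may replace $c$ by $c+1$. By induction, $C$ vanishes on $\cF$. The objects $\pi_*N$ for $N\in\cF$ generate $\cA_\bP$, so the proposition follows.
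\end{proof}

Hence $\LL$ is fully faithful. Its compatibility with change of level follows from \eqref{eq:psihecke}, Grothendieck duality and $\check\pi^!\approx\check\pi^*$. The diagonal is a section of a projection $\check\pi$, so $d^!\cO\approx\cO$. Proposition \ref{prop:image} therefore gives $\LL(E_\lambda)\approx d_*\cL_\lambda$.

Finally, \eqref{eq:psi} says that $\RHom(\LL M,\cP)\cong\RHom(M,\iota\cP)$. For $h\in K^b(\cH)$ with dual $h^\vee$, we obtain
\[
\RHom(\LL(M*_xh),\cP)\cong\RHom(M,\iota(\cP*_x\cK_{h^\vee}))\cong\RHom(\LL M*_x\cK_h,\cP).
\]
By duality, a coherent complex is determined by the functor that it represents on perfect complexes in this way. This proves the compatibility with Hecke functors.

\subsection{The essential image}
We finish the proofs of the main theorems by following singular supports along galleries of Borel subalgebras.

\begin{proof}[Proof (of Theorem \ref{thm:main})]
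Let $\cI_\bP$ be the essential image of $\LL$. It is thick, and the categories $\cI_\bP$ are stable under $\check\pi_*$ and $\check\pi^*$. By \eqref{eq:wak}, $\cI_\bB$ is stable under tensoring with the line bundles $\cL_{x,\lambda}$. Their products generate $\Perf^\GG(Z_\bB)$, so $\cI_\bB$ is stable under tensoring with all perfect complexes.

Let $\Lambda_0\subset\Sing Z_\bB$ be the part that lies over the diagonal. The $\cL_\lambda$ generate $\Coh^\GG(X_B)$. By Proposition \ref{prop:ag}(2), the objects $d_*\cL_\lambda$ therefore generate $\Coh^\GG_{\Lambda_0}(Z_\bB)$. We have $\Lambda_0\subset\Lambda$, and the operations $\check\pi_*$ and $\check\pi^*$ on singular supports do not change the $N_x$. The $E_\lambda$ generate all the categories $\cA_\bP$ under $\pi_*$ and $\pi^*$. Hence $\cI_\bP\subset\Coh^\GG_\Lambda(Z_\bP)$.

We prove the reverse inclusion first for $\bP=\bB$. Suppose that $\Coh^\GG_C(Z_\bB)\subset\cI_\bB$ for a closed conical subset $C$. Fix $x\in S$ and a simple reflection $s\in W$, and let $\check\pi_s$ be the corresponding projection in the factor at $x$. By Proposition \ref{prop:ag}, the same inclusion holds for $C\cup\check\pi_s^*\check\pi_{s*}C$. The points of $\check\pi_s^*\check\pi_{s*}C$ are obtained by the following move. Start with a point of $C$ such that $N_x\in\fp^\perp$, where $\fp\supset\fb_x$ is the minimal parabolic subalgebra of type $s$. Then replace $\fb_x$ by any Borel subalgebra of $\fp$ that contains $\epsilon$.

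We claim that every point $(\epsilon,(\fb_x),(N_x))$ of $\Lambda$ is reached from $\Lambda_0$ by at most $|S|\,l(w_0)$ moves. The $N_x$ generate a solvable Lie algebra, and $\epsilon$ commutes with them. So one Borel subalgebra $\fb$ contains $\epsilon$ and all the $N_x$. Since the $N_x$ are nilpotent, $(\epsilon,(\fb)_{x\in S},(N_x))$ is a point of $\Lambda_0$. For each $x$, join $\fb$ to $\fb_x$ by a minimal gallery of Borel subalgebras. Every member of this gallery contains $\fb\cap\fb_x$, so it contains $\epsilon$ and $N_x$. If $\fb'$ and $\fb''$ are consecutive members and $\fp=\fb'+\fb''$, then $N_x\in\fb'^\perp\cap\fb''^\perp=\fp^\perp$. Each step of the gallery is therefore an allowed move. This proves the claim, and so $\cI_\bB=\Coh^\GG_\Lambda(Z_\bB)$.

For general $\bP$, take a point of $\Lambda\subset\Sing Z_\bP$, and choose Borel subalgebras $\fb_x\subset\fp_x$ that contain $\epsilon$. We have $N_x\in\fp_x^\perp\subset\fb_x^\perp$, so the point lies in the direct image of $\Lambda\subset\Sing Z_\bB$. Proposition \ref{prop:ag}(2) completes the proof.
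\end{proof}

\begin{proof}[Proof (of Theorem \ref{thm:intro})]
The graded equivalence and the statement on basic Eisenstein series follow from Theorem \ref{thm:main} and Proposition \ref{prop:koszul}. This equivalence turns the half Tate twist $\langle1\rangle[-1]$ into the grading shift on $\Loc_\bP$.

By \eqref{eq:weights}, summing morphisms over all half Tate twists gives the morphisms of geometric sheaves. On the other side, summing over all grading shifts gives the morphisms of nonequivariant sheaves on $\Loc_\bP$. So the equivalence descends to the thick subcategories generated by the images of the two forgetful functors. The first is $\overline{\cA}_\bP$. The second is all of $\Coh(\Loc_\bP)_{\mathrm{unip}}$, by Proposition \ref{prop:ag}(3) for the smooth affine map $\Loc_\bP\to\Loc_\bP/\Gm$.
\end{proof}

\begin{rem}
Theorem \ref{thm:intro} has no nilpotent singular support condition on $\Loc_\bP$. This is because we use constructible sheaves, and the constant sheaf on $\mathrm{pt}/G$ is constructible but not compact. The same distinction occurs in the derived Satake equivalence \cite[\S12]{ag}.
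\end{rem}

\begin{cor}\label{cor:algebra}
The functor $M\mapsto\RHom_{Z_\bP}(\cE((m_{P_x})_x),\LL M)$ embeds $\cA_\bP$ fully faithfully in the bounded derived category of finitely generated $\GG$-equivariant $A_\bP$-modules. The algebra $A_\bP$ is free of finite rank over $\kk[\cg]$. At Iwahori level, each object of $\cH$ acts at $x$ through a bimodule over the tensor factor at $x$. Moreover, $\cA_\bP$ and $\overline{\cA}_\bP$ do not depend on the positions of the marked points or on the finite field.
\end{cor}

\begin{proof}
Combine Theorem \ref{thm:main} with the discussion after Definition \ref{defn:A}. The last claim follows from Theorem \ref{thm:intro}.
\end{proof}

\begin{ex}
Take $G=SL_2$ and $|S|=3$, and let $\alpha$ be the positive coroot. The trivial bundles form the open substack $G\backslash(\PP^1)^3$ of $\Bun_\bB$. There $E_0$ is the constant sheaf on the small diagonal, and $E_\alpha$ is the extension by zero from the open orbit. A transverse slice to the diagonal is a plane, and it meets the open orbit in the complement of three lines. It follows that
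\[
\Ext^r(E_0,E_\alpha)=H^{r-1}_c(\PP^1\setminus\{0,1,\infty\}).
\]
So $\Ext^2$ has dimension two and weight zero, and $\Ext^3$ has dimension one and weight two. On the dual side, the first space is the space of linear functions on $\{(N_x)\in(\check\fb^\perp)^3\mid\sum N_x=0\}$. The second is the first Lie algebra cohomology of $\check\fb^\perp$.
\end{ex}

\section{The $\mathfrak{gl}_n$ case}\label{sec:gln}

\subsection{Star-shaped quivers}
We translate the theorem for $G=GL_n$ into the language of quivers.

Let $\Gamma$ be a star-shaped diagram with central vertex $\star$ and with one leg of $p_x-1$ vertices for each $x\in S$. Let $\mathbb X$ be the weighted projective line with weight $p_x$ at $x$. Let $v$ be a dimension vector with $v_\star=n$ that weakly decreases along each leg. It determines a type of partial flag at each $x$, and hence a level $\bP$. The stack $\Bun_\bP$ is the stack of vector bundles on $\mathbb X$ of type $v$ and of arbitrary degree. We write $\cA_v=\cA_\bP$.

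Let $\mathfrak M_v$ be the derived stack of $v$-dimensional modules over the preprojective algebra of $\Gamma$. Let $\mathfrak M_v^\circ$ be the open substack on which all arrows pointing toward $\star$ are injective.

\begin{cor}\label{cor:quiver}
For every $\Gamma$ and $v$ as above, $\cA_v$ is equivalent to the category of $\Gm$-equivariant coherent complexes on $\mathfrak M_v^\circ$ that are supported on nilpotent modules.
\end{cor}

\begin{proof}
On $\mathfrak M_v^\circ$, the Hamiltonian reduction at the vertices of one leg is the cotangent bundle of the partial flag variety \cite[\S7]{nak}. The remaining equation, at $\star$, is $\sum_xN_x=0$, where $N_x$ is the composite of the two arrows between $\star$ and the leg at $x$. Thus $\mathfrak M_v^\circ=\Loc_\bP$. The space at each vertex embeds in the space at $\star$. By the preprojective relations, a path then acts through a monomial in the $N_x$ whose degree is the number of outward steps of the path. So the module is nilpotent exactly when the $N_x$ are simultaneously strictly triangular. Now apply Theorem \ref{thm:intro}.
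\end{proof}

\subsection{Decategorification comments}
We describe where the generators of the quantum loop algebra go.

In the Hall algebra of $\mathbb X$, the line bundles $\cO(k)$ give the Drinfeld generators $x^+_{\star,k}$ of the quantum loop algebra of $\Gamma$ \cite{kap,sch,djx}. Up to normalization, a product of $n$ such generators is the Frobenius trace function of $\pi_*E_\lambda$, where $\pi$ forgets all the flags and the entries of $\lambda$ record the loop degrees. By Theorem \ref{thm:main}, its coherent counterpart is the direct image of $\cL_\lambda$ along the Grothendieck resolution $X_B\to\mathfrak{gl}_n$. This is the form of the monomials in the coherent Hall category of \cite{svv}.

Each leg gives an action of $U_q^+(\hat{\mathfrak{sl}}_{p_x})$ by Hecke modifications along the simple torsion sheaves at $x$. The generators attached to the vertices of the leg are functors $\pi_*\pi^*$, which become $\check\pi_*\check\pi^*$ under $\LL$. The affine generator is the conjugate of one of these by the rotation of the lattice chain at $x$. At Iwahori level, this rotation is a length zero element of $\cH$, and it acts through the bimodule of Corollary \ref{cor:algebra}. So the same module categories carry the loop generators at $\star$ and these affine symmetries.

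When $\Gamma$ is affine, of type $D_4$, $E_6$, $E_7$ or $E_8$, the loop algebra is quantum toroidal. Corollary \ref{cor:quiver} applies to these diagrams and to all wild star-shaped diagrams, where the Kac--Moody presentation used in \cite{qunell} is not available.

\begin{thebibliography}{ABG}

\bibitem[AJS]{ajs} H.~H. Andersen, J.~C. Jantzen and W.~Soergel, \emph{Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

\bibitem[AG]{ag} D.~Arinkin and D.~Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

\bibitem[ABG]{abg} S.~Arkhipov, R.~Bezrukavnikov and V.~Ginzburg, \emph{Quantum groups, the loop Grassmannian, and the Springer resolution}, J. Amer. Math. Soc. 17 (2004).

\bibitem[BN]{bzn} D.~Ben-Zvi and D.~Nadler, \emph{Betti geometric Langlands}, Proc. Sympos. Pure Math. 97.2 (2018).

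\bibitem[Be]{bez} R.~Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).

\bibitem[BF]{bf} R.~Bezrukavnikov and M.~Finkelberg, \emph{Equivariant Satake category and Kostant--Whittaker reduction}, Mosc. Math. J. 8 (2008).

\bibitem[BM]{bm} R.~Bezrukavnikov and I.~Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).

\bibitem[Br]{bra} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups 8 (2003).

\bibitem[De]{del} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem[Do]{dodd} C.~Dodd, \emph{Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras}, arXiv:1108.4028.

\bibitem[DJX]{djx} R.~Dou, Y.~Jiang and J.~Xiao, \emph{Hall algebra approach to Drinfeld's presentation of quantum loop algebras}, arXiv:1002.1316.

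\bibitem[GLC]{glc} D.~Arinkin, D.~Beraldo, J.~Campbell, L.~Chen, J.~F{\ae}rgeman, D.~Gaitsgory, K.~Lin, S.~Raskin and N.~Rozenblyum, \emph{Proof of the geometric Langlands conjecture I--V}, series of preprints (2024).

\bibitem[HL]{hl} Q.~P. Ho and P.~Li, \emph{Revisiting mixed geometry}, arXiv:2202.04833.

\bibitem[Ka]{kap} M.~Kapranov, \emph{Eisenstein series and quantum affine algebras}, J. Math. Sci. 84 (1997).

\bibitem[La]{laf} V.~Lafforgue, \emph{Quelques calculs reli\'es \`a la correspondance de Langlands g\'eom\'etrique pour $\PP^1$}, preprint (2009).

\bibitem[Lu]{lus} G.~Lusztig, \emph{Hecke algebras and Jantzen's generic decomposition patterns}, Adv. Math. 37 (1980).

\bibitem[MaR]{mr} C.~Mautner and S.~Riche, \emph{Exotic tilting sheaves, parity sheaves on affine Grassmannians, and the Mirkovi\'c--Vilonen conjecture}, J. Eur. Math. Soc. 20 (2018).

\bibitem[MR1]{mir1} I.~Mirkovi\'c and S.~Riche, \emph{Linear Koszul duality}, Compos. Math. 146 (2010).

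\bibitem[MR2]{mir2} I.~Mirkovi\'c and S.~Riche, \emph{Iwahori--Matsumoto involution and linear Koszul duality}, Int. Math. Res. Not. (2015).

\bibitem[NY]{ny} D.~Nadler and Z.~Yun, \emph{Geometric Langlands correspondence for $SL(2)$, $PGL(2)$ over the pair of pants}, Compos. Math. 155 (2019).

\bibitem[Na]{nak} H.~Nakajima, \emph{Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras}, Duke Math. J. 76 (1994).

\bibitem[Qu]{qunell} S.~Qunell, \emph{2-categorical affine symmetries of quantum enveloping algebras}, arXiv preprint (2025).

\bibitem[Sa]{saf} T.~Saffat, \emph{Hecke action on tamely ramified Eisenstein series over $\PP^1$}, arXiv preprint (2023).

\bibitem[Sc]{sch} O.~Schiffmann, \emph{Noncommutative projective curves and quantum loop algebras}, Duke Math. J. 121 (2004).

\bibitem[SY]{sy} O.~Schiffmann and F.~Yang, \emph{KLR-Schur algebra of coherent sheaves on the projective line: tilting and PBW bases}, arXiv:2603.01265.

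\bibitem[SVV]{svv} P.~Shan, M.~Varagnolo and E.~Vasserot, \emph{Coherent categorification of quantum loop algebras: the $SL(2)$ case}, arXiv:1912.03325.

\bibitem[VV]{vv} M.~Varagnolo and E.~Vasserot, \emph{K-theoretic Hall algebras, quantum groups and super quantum groups}, arXiv:2011.01203.

\end{thebibliography}

\end{document}
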